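\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\floor#1{\lfloor #1 \rfloor}
\def\ceil#1{\lceil #1 \rceil}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}


\title[Sharp deviations for the excited random walk]{Sharp deviation estimates for the excited random walk in dimension $d \geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the excited random walk in any dimension $d\geq 2$ and with any bias, we find the exact logarithmic asymptotics of the slowdown probabilities, of the moderate deviations, and of the tail of the regeneration times. The probability of making no progress during $n$ steps is
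$\exp(-(c_*+o(1))\,n^{\frac{d-1}{d+1}}(\log n)^{\frac{2}{d+1}})$, with an explicit constant $c_*$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$ and $p\in(1/2,1]$, and let $e_1,\ldots,e_d$ be the canonical basis of $\Z^d$. The excited random walk $(X_n)_{n\geq0}$ starts at the origin and moves as a simple random walk, except when it leaves a site for the first time. On such an occasion, the steps $+e_1$ and $-e_1$ have probabilities $p/d$ and $(1-p)/d$ instead of $1/(2d)$. We write $\P_0$ for its law and $Z_n:=X_n\cdot e_1$.

The model is due to Benjamini and Wilson~\cite{BenWil}, who showed that $Z_n\to+\infty$, and that the growth is linear when $d\geq4$. Kozma~\cite{Koz1,Koz2} obtained linear growth for $d=3$ and $d=2$. B\'erard and Ram\'{\i}rez~\cite{BerRam} then proved that, for all $d\geq2$, $Z_n$ obeys a law of large numbers with speed $v>0$ and a functional central limit theorem with variance $\sigma^2>0$. Their proof rests on the bound
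\begin{equation}\label{e:old}
\P_0(\kappa\geq n)\leq\exp\big(-n^{1/19+o(1)}\big)
\end{equation}
for the first regeneration time $\kappa$. Menshikov, Popov, Ram\'{\i}rez and Vachkovskaia~\cite{MPRV} extended these limit theorems to random cookie environments, and proved a stretched exponential bound, with an unspecified exponent, for a much larger class of walks (see also~\cite{MenPop}, and the survey~\cite{KosZer}).

In dimension one, the cost of a violation of the law of large numbers is known. Peterson~\cite{Pet} showed that, for a multi-excited walk with total drift $\delta>2$ per site, slowdowns have probability $n^{1-\delta/2+o(1)}$. For $d\geq 2$, to our knowledge, not even the correct exponent in~\eqref{e:old} has been identified.

In this paper, we obtain the exponent, a logarithmic correction and the constant, and we deduce the sharp form of both limit theorems on the logarithmic scale. Let
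$$\alpha:=\frac{d-1}{d+1},\qquad a(t):=t^{\alpha}\big(\log(e+t)\big)^{1-\alpha}\quad(t\geq0).$$
Let $\omega$ be the volume of the unit ball of $\R^{d-1}$, let $\lambda$ be the principal Dirichlet eigenvalue of $-\sum_i\partial_i^2$ in this ball, and put
$$c_*:=\frac{d+1}{2}\left(\frac{(2p-1)\,\omega}{d(d+1)}\right)^{\frac{2}{d+1}}\left(\frac{\lambda}{d(d-1)}\right)^{\frac{d-1}{d+1}}.$$
For instance, $c_*=\frac34\big(\pi(2p-1)/3\big)^{2/3}$ when $d=2$.

\begin{theorem}\label{t:main}
Let $p\in(1/2,1]$ and $d\geq2$.
\begin{itemize}
\item[(i)] (Rate in the law of large numbers). For every $v'\in[0,v)$,
$$\lim_{n\to\infty}\frac{\log\P_0(Z_n\leq v'n)}{n^{\frac{d-1}{d+1}}(\log n)^{\frac2{d+1}}}=-c_*\Big(1-\frac{v'}{v}\Big)^{\frac{d-1}{d+1}}.$$
The probabilities $\P_0(Z_n\leq v'n)$ for $v'<0$, and $\P_0(Z_n\geq v'n)$ for $v'>v$, decay at least exponentially in $n$.

\item[(ii)] (Beyond the central limit theorem). Let $x_n/\sqrt n\to+\infty$. If $x_n\leq vn$, then
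$$-\log\P_0(Z_n\leq vn-x_n)\sim I_n(x_n),$$
where
$$I_n(x):=\min_{0\leq t\leq x/v}\left\{\frac{(x-vt)^2}{2\sigma^2n}+c_*a(t)\right\}.$$
If $x_n=o(n)$, then $-\log\P_0(Z_n\geq vn+x_n)\sim x_n^2/(2\sigma^2n)$.

\item[(iii)] (Regeneration times). As $n\to\infty$, $-\log\P_0(\kappa\geq n)\sim c_*a(n)$.
\end{itemize}
\end{theorem}

Part (ii) locates the end of the Gaussian regime. If $x_n^*:=n^{\frac{d+1}{d+3}}(\log n)^{\frac2{d+3}}$, then $I_n(x_n)\sim x_n^2/(2\sigma^2n)$ for $x_n\ll x_n^*$, whereas $I_n(x_n)\sim c_*a(x_n/v)$ for $x_n\gg x_n^*$.

The obvious way of slowing the walk down is to visit every site of a ball and then stay inside it. This costs $\exp(-Cn^{d/(d+2)})$, the order found by Donsker and Varadhan~\cite{DonVar} for the range of the simple random walk, and it is not optimal. It is cheaper to confine the walk to a cylinder with axis $e_1$, of radius $t$ and length $L\gg t$, and to let it discover the sites gradually. The lateral confinement costs $\lambda n/(2dt^2)$ in the exponent. The excitation at a site at distance $j$ from the right end of the cylinder costs only $b/j$, where $b:=(2p-1)/d$, so each line parallel to $e_1$ costs about $b\log L$. Taking $L\approx n^{1/(d+1)}$ leads to
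\begin{equation}\label{e:min}
\min_{t>0}\left\{\frac{\lambda n}{2dt^2}+b\,\omega\,t^{d-1}\,\frac{\log n}{d+1}\right\}=c_*\,n^{\alpha}(\log n)^{1-\alpha}.
\end{equation}

The main work is to show that no strategy does better. As in~\cite{DonVar}, we use exponential martingales and the Faber--Krahn inequality. However, the second term in~\eqref{e:min} is produced by a thin layer at the boundary of the range, in which all scales of the local time contribute equally, so that a coarse graining at one scale would miss it. We replace the square root of the local time by the solution of an obstacle problem with few constraints, and build the martingale from this solution. The constraints are selected by an energy increment argument, of the kind used for weak regularity lemmas~\cite{FriKan}. The passage from the tail of $\kappa$ to part (ii) follows the classical truncation method for sums with Weibull-like tails, for which rate functions of the form $I_n$ go back to Nagaev~\cite{Nag}.

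The length scale $n^{1/(d+1)}$ has appeared recently for related models. It is the radius of the range of the centrally excited walk~\cite{BNPS}. For the once-reinforced walk, Bou-Rabee and Peres~\cite{BouPer} showed that the range is smaller than $cn^{d/(d+1)}$ with probability at most $\exp(-cn^{\alpha})$. Their bound has the same power of $n$ as our Proposition~\ref{p:range}; its proof is different and is not used here.

Notations are collected in Section~\ref{not}. In Section~\ref{rs}, we recall the renewal structure, state the key estimates, and deduce Theorem~\ref{t:main} from them. These estimates are proved in Section~\ref{s:estimate}.

\section{Notations}\label{not}

A site is written $x=(x_1,y)$ with $y\in\Z^{d-1}$, and $x_1$ is called its level. We write $x'\sim x$ when $x$ and $x'$ are neighbors. For $f:\Z^d\to\R$, let
$$\Delta f(x):=\frac1{2d}\sum_{x'\sim x}\big(f(x')-f(x)\big),\qquad \partial f(x):=\frac{f(x+e_1)-f(x-e_1)}2,$$
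$$\En(f):=\frac1{2d}\sum_{\{x,x'\}:\,x\sim x'}\big(f(x')-f(x)\big)^2 .$$
Let $\F_k:=\sigma(X_0,\ldots,X_k)$, and define the range and the local time by
$$V_n:=\{X_0,\ldots,X_{n-1}\},\qquad \ell_n(x):=\#\{0\leq k<n;\ X_k=x\}.$$
We say that $X_k$ is fresh if $X_k\notin V_k$. With $b=(2p-1)/d\in(0,1/2]$, the law of the walk is characterized by
\begin{equation}\label{e:step}
\E_0\big(f(X_{k+1})\,|\,\F_k\big)=\big(f+\Delta f+b\,\un(X_k\notin V_k)\,\partial f\big)(X_k).
\end{equation}
In particular $N_k:=b|V_k|-Z_k$ is a martingale. Since $|Z_{k+1}-Z_k|\leq 1$, the Azuma--Hoeffding inequality gives, for every stopping time $S$ and $m,t>0$, on $\{S<\infty\}$,
\begin{equation}\label{e:azuma}
\P_0\Big(\max_{k\leq t}\,(N_{S+k}-N_S)\geq m\,\Big|\,\F_S\Big)\leq e^{-m^2/(2t)}.
\end{equation}
Note that $Z_S-Z_{S+k}\leq N_{S+k}-N_S$.

The function $a$ is increasing and $a(t)/t$ is decreasing. Hence $a$ is subadditive, and $a(\theta t)\geq\theta a(t)$ for $\theta\in[0,1]$. The letters $c,C$ denote positive constants which may change from line to line. They depend only on $d$, $p$ and on the small parameters $\delta$, $\epsilon$ fixed in the proof at hand.

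\section{The renewal structure}\label{rs}

Following~\cite{SznZer,BerRam}, call $k\geq1$ a regeneration time if $Z_i<Z_k<Z_j$ for all $i<k<j$, and let $D:=\inf\{k\geq1;\ Z_k\leq0\}$. (In~\cite{BerRam}, $D$ is defined with $Z_k=0$. Since $Z_k\to+\infty$, this changes neither the regeneration times nor the event $\{D=\infty\}$, up to null sets.) We use the following results of~\cite[Section 3]{BerRam}.
\begin{itemize}
\item One has $\P_0(D=\infty)>0$. We set $\hP:=\P_0(\,\cdot\,|\,D=\infty)$.
\item There are a.s. infinitely many regeneration times $\kappa=\kappa_1<\kappa_2<\cdots$. For each $k$, the path $(X_{\kappa_k+i}-X_{\kappa_k})_{i\geq0}$ has law $\hP$ and is independent of the path up to time $\kappa_k$.
\item The law of large numbers and the functional central limit theorem hold for $Z_n$, with $v=\hE Z_\kappa/\hE\kappa\in(0,1]$ and $\sigma^2=\hE(Z_\kappa-v\kappa)^2/\hE\kappa\in(0,\infty)$.
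\end{itemize}
The second property also holds under $\hP$, since $\{D=\infty\}$ is determined by the path up to time $\kappa$.

\begin{remark}\label{r:record}
Let $S$ be the time of the first visit to a level $h\geq1$. Neither $X_S$ nor any site of level larger than $h$ has been visited before $S$. So, given $\F_S$, the path $(X_{S+i}-X_S)_{i\geq 0}$, stopped at the first time $i\geq1$ with $Z_{S+i}\leq h$, has the law of $(X_i)_{i\geq 0}$ stopped at $D$.
\end{remark}

The next two statements are proved in Section~\ref{s:estimate}. The first one contains Theorem~\ref{t:main}~(iii).

\begin{prop}\label{p:tail}
As $n$ goes to infinity,
$$-\log\P_0(\kappa\geq n)\sim-\log\hP(\kappa\geq n)\sim c_*a(n).$$
Moreover, $\E_0\exp(\theta(Z_\kappa-v\kappa))<\infty$ for some $\theta>0$.
\end{prop}

\begin{lemma}\label{l:slow}
Let $L_n:=\ceil{n^{1/(d+1)}}$.
\begin{itemize}
\item[(i)] One has $\P_0(Z_n\leq0)\geq\exp(-(c_*+o(1))a(n))$.
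\item[(ii)] There is an event $E_n\subset\{D=\infty,\ \kappa>n\}$, of probability at least $\exp(-(c_*+o(1))a(n))$, on which the first visit to level $L_n$ is a regeneration time and belongs to $[n,n+4L_n]$. Given $E_n$, the increments of the walk after this time have law $\hP$.
\end{itemize}
\end{lemma}

Put $\kappa_0:=0$, $\bar\tau:=\hE\kappa$ and, for $i\geq0$,
$$\tau_i:=\kappa_{i+1}-\kappa_i,\qquad Y_i:=v\tau_i-(Z_{\kappa_{i+1}}-Z_{\kappa_i}).$$
The pairs $(\tau_i,Y_i)$ are independent. For $i\geq1$ (and for $i\geq0$ under $\hP$) they are identically distributed, and $Y_i$ has mean $0$ and variance $\sigma^2\bar\tau$. Also $|Y_i|\leq\tau_i$.

\begin{lemma}\label{l:gauss}
Let $0<\delta<1/4$ and $\sqrt n\ll z_n\ll n$, and fix a sign $\pm$. For all large $n$, there is an integer $k$ such that
$$\hP\big(\kappa_k\leq(1-\delta)n,\ \pm(Z_{\kappa_k}-v\kappa_k)\geq z_n\big)\geq\exp\left(-\frac{z_n^2}{2(1-4\delta)\sigma^2n}\right).$$
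\end{lemma}

\begin{proof}
Let $\Phi(A)$ be the probability that a standard normal variable exceeds $A$. Fix $A$ so large that $-\log\Phi(A)<\frac{A^2}2\cdot\frac{1-3\delta}{1-4\delta}$. Let
$$j:=\ceil{z_n^2/((1-3\delta)A^2\sigma^2n)},\qquad m:=\floor{(1-2\delta)n/(\bar\tau j)},\qquad k:=jm.$$
Both $j$ and $m$ tend to infinity. Split the first $k$ pairs $(\tau_i,Y_i)$ into $j$ groups of size $m$. By the law of large numbers and the central limit theorem, a given group satisfies $\sum\tau_i\leq(1-\delta)n/j$ and $\mp\sum Y_i\geq A\sigma\sqrt{\bar\tau m}$ with probability $\Phi(A)+o(1)$. If all the groups do, the event of the lemma occurs, because $jA\sigma\sqrt{\bar\tau m}\geq z_n$ for large $n$. This has probability $(\Phi(A)+o(1))^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $x=x_n$, fix a small $\delta>0$, and let $k_n:=\ceil{(1+\delta)n/\bar\tau}$. As the $\tau_i$ are non-negative, Chernoff's bound gives
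\begin{equation}\label{e:number}
\P_0(\kappa_{k_n+1}\leq n)\leq e^{-cn}.
\end{equation}
Observe that $I_n(x)\to\infty$ and $I_n(x)\leq c_*a(x/v)\leq c_*a(n)$ when $\sqrt n\ll x\leq vn$.

\smallskip\noindent\emph{Upper bound for the left tail.}
By~\eqref{e:number} and Proposition~\ref{p:tail}, we may assume that $\kappa_k\leq n<\kappa_{k+1}$ for some $1\leq k\leq k_n$. Let $y:=(\log n)^3$ and
$$W_k:=\sum_{i=1}^kY_i\un(\tau_i\leq y),\qquad B_k:=\sum_{i=0}^k\tau_i\un(\tau_i>y).$$
Since $Z_n\geq Z_{\kappa_k}$, we have
$$vn-Z_n\leq\sum_{i=0}^{k-1}Y_i+v\tau_k\leq W_k+vB_k+2y.$$
So $Z_n\leq vn-x$ forces $W_k+vB_k\geq(1-\delta)x$ for large $n$. Let $t$ be the largest number of the form $j\delta x/v$, with $j\in\{0,\ldots,\ceil{1/\delta}\}$, that does not exceed $B_k$, and let $z:=((1-2\delta)x-vt)_+$. Then $B_k\geq t$, and either $z=0$ or $W_k\geq z$.

Fix one of the finitely many possible values of $t$. Let $\beta:=(1-\delta)c_*$ and
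$$\theta:=\min\left(\frac{z}{(1+2\delta)\sigma^2n},\ \frac1{y\log n}\right).$$
Proposition~\ref{p:tail} shows that $\E_0e^{\beta a(\tau_0)}<\infty$ and that $\E_0(e^{\beta a(\tau_1)};\tau_1>y)=O(n^{-2})$, because $a(y)\gg\log n$. Likewise $\E_0(Y_1;\tau_1\leq y)=O(n^{-2})$. As $\theta y\to0$, it follows that
$$\log\E_0\exp\big(\theta Y_1\un(\tau_1\leq y)+\beta a(\tau_1)\un(\tau_1>y)\big)\leq(1+o(1))\frac{\theta^2\sigma^2\bar\tau}2+O(n^{-2}).$$
By the subadditivity of $a$ and the maximal inequality for non-negative supermartingales,
\begin{multline*}
\P_0\big(\exists k\leq k_n:\ \theta W_k\geq\theta z,\ B_k\geq t\big)\\
\leq C\exp\Big(-\theta z+(1+2\delta)\frac{\theta^2\sigma^2n}2-\beta a(t)\Big).
\end{multline*}
If $\theta=1/(y\log n)$, the right-hand side is at most $C\exp(-cn/(\log n)^8)$, which is negligible. Otherwise it is at most
$$C\exp\big(-(1-2\delta)I_n((1-2\delta)x)\big)\leq C\exp\big(-(1-2\delta)^3I_n(x)\big).$$
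Summing over $t$ and letting $\delta\to0$ gives the desired bound.

\smallskip\noindent\emph{Upper bound for the right tail.}
If $Z_n\geq vn+x$, the level $\ceil{vn+x}$ is reached by time $n$. By Remark~\ref{r:record}, the first visit to this level is then a regeneration time with conditional probability $\P_0(D=\infty)$. With~\eqref{e:number}, this yields
$$\P_0(Z_n\geq vn+x)\leq Ce^{-cn}+C\,\P_0\Big(\max_{k\leq k_n}\sum_{i=0}^{k}(-Y_i)\geq x\Big).$$
By Proposition~\ref{p:tail}, $\E_0e^{-\theta Y_0}$ is bounded for small $\theta>0$, and $\log\E_0e^{-\theta Y_1}\sim\theta^2\sigma^2\bar\tau/2$ as $\theta\downarrow0$. Hence, for all small enough $\theta>0$ and large $n$,
\begin{equation}\label{e:right}
\P_0(Z_n\geq vn+x)\leq Ce^{-cn}+C\exp\Big(-\theta x+(1+2\delta)\frac{\theta^2\sigma^2n}2\Big).
\end{equation}
When $x=o(n)$, take $\theta=x/(\sigma^2n)$ and let $\delta\to0$.

\smallskip\noindent\emph{Lower bounds.}
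By the functional central limit theorem,
\begin{equation}\label{e:rest}
\hP\Big(\max_{k\leq n}|Z_k-vk|\leq\delta x/2\Big)\to1.
\end{equation}
For the right tail, use Lemma~\ref{l:gauss} with $z_n=(1+\delta)x$, and apply~\eqref{e:rest} to the path after $\kappa_k$.

For the left tail, we may assume that $x/n$ converges. Suppose first that $x=o(n)$, and let $t$ achieve the minimum in $I_n(x)$. We ask the walk to go through three successive phases, separated by regeneration times. The first one is the event $E_{\ceil{(1+\delta)t}}$ of Lemma~\ref{l:slow}. The second one is the event of Lemma~\ref{l:gauss}, with the minus sign and $z_n=(1+\delta)(x-vt)$. The third one is the event in~\eqref{e:rest}. If $(1+\delta)vt\leq\delta x/4$, we replace the first phase by $\{D=\infty\}$, and if $z_n\leq\delta x/4$, we omit the second phase. For large $n$, the first two phases end at a time $k\leq n$ at which $vk-Z_k\geq(1+\delta/2)x$. Therefore $Z_n\leq vn-x$. The probability of this scenario is at least $\exp(-(1+O(\delta)+o(1))I_n(x))$, where $O(\delta)$ involves an absolute constant.

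If $x/n$ has a positive limit, then $I_n(x)\sim c_*a(x/v)$, since $a(n)=o(n)$. If the limit is less than $v$, we use only the first and third phases, with $t=x/v$. If it equals $v$, we use Lemma~\ref{l:slow}~(i). This proves (ii).

\smallskip\noindent\emph{Proof of (i).}
For $0\leq v'<v$, apply (ii) with $x=(v-v')n$. For $v'<0$, use~\eqref{e:azuma}. For $v'>v$, use~\eqref{e:right} with a small fixed $\theta$.
\end{proof}

\begin{remark}
The coordinates $X_n\cdot e_j$, $j\geq2$, are martingales with bounded increments. Theorem~\ref{t:main}~(i) therefore implies that $X_n/n$ satisfies a large deviation principle in $\R^d$ at speed $a(n)$. The rate function equals $c_*(1-v'/v)^\alpha$ at $v'e_1$ for $0\leq v'\leq v$, and is infinite elsewhere.
\end{remark}

\section{Estimate on the tail of $\kappa$}\label{s:estimate}

\subsection{Confinement in a cylinder}

\begin{proof}[Proof of Lemma~\ref{l:slow}]
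Write $L=L_n$, and let $t$ achieve the minimum in~\eqref{e:min}. Then $t$ is of order $(n/\log n)^{1/(d+1)}$, so $t=o(L)$. Let $B$ be the set of points of $\Z^{d-1}$ in the ball of radius $t$ centered at the origin, so that $|B|\sim\omega t^{d-1}$. Let $\psi\geq0$ be the principal Dirichlet eigenfunction of $B$: it vanishes outside $B$, and $\sum_{y'\sim y}(\psi(y)-\psi(y'))=\lambda_B\psi(y)$ on $B$. Inserting rescaled smooth functions in the Rayleigh quotient gives $\lambda_B\leq(1+o(1))\lambda/t^2$. After a translation of $B$, we may assume that $\psi(0)=\max\psi=1$.

Let $\mathcal C:=\{1,\ldots,L-1\}\times B$, and let $g(x):=\sin(\pi x_1/L)\psi(y)$ on $\mathcal C$ and $g:=0$ elsewhere. On $\mathcal C$, we have $\Delta g=-\mu g$, where
$$\mu=\frac{\lambda_B+2-2\cos(\pi/L)}{2d}\leq(1+o(1))\frac{\lambda}{2dt^2},$$
and
$$\partial g(x)=\sin(\pi/L)\cot(\pi x_1/L)\,g(x)\geq-\frac{g(x)}{L-x_1}.$$
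Put $b':=b/(1-\mu)$ and $m(x):=1-b'/(L-x_1)$. For large $n$, $m\in[1/3,1]$ on $\mathcal C$.

Start the walk at a site $x_0\in\mathcal C$, with an arbitrary set of previously visited sites. By~\eqref{e:step},
$$\un(X_0,\ldots,X_k\in\mathcal C)\;g(X_k)\,(1-\mu)^{-k}\prod_{i<k,\ X_i\text{ fresh}}m(X_i)^{-1}$$
is a submartingale. Each site is fresh at most once, and $g\leq 1$. So the walk stays in $\mathcal C$ during $n$ steps with probability at least
$$g(x_0)(1-\mu)^n\prod_{x\in\mathcal C}m(x)\geq g(x_0)(1-\mu)^n\big(cL^{-b'}\big)^{|B|}.$$
For $x_0=(1,0)$ or $x_0=(L-1,0)$, we have $g(x_0)=\sin(\pi/L)$, and this bound is at least $\exp(-(c_*+o(1))a(n))$ by~\eqref{e:min}. The choice $x_0=(L-1,0)$ and a translation give (i).

For (ii), let $E_n$ be the following event. The first step is $+e_1$, and the walk stays in $\mathcal C$ until time $n$. It then repeats the three steps $+e_2,-e_2,-e_1$ until it is at level $1$, makes $L-1$ steps $+e_1$, and stays at levels larger than $L$ ever after. There are at most $4L=o(a(n))$ prescribed steps. Each of them has conditional probability at least $1/(2d)$, even if $p=1$, since the steps $-e_1$ are made from sites which are not fresh. The return to level $1$ excludes any regeneration up to time $n$. The remaining assertions follow from Remark~\ref{r:record}.
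\end{proof}

\subsection{Approximation of the local time}

The next three subsections are devoted to the following estimate.

\begin{prop}\label{p:range}
Let $0<\epsilon<1/10$ and $0<\beta<(1-9\epsilon)c_*$. For all large $n$,
$$\P_0\big(|V_n|\leq n^{\frac{d+\epsilon}{d+1}}\big)\leq e^{-\beta a(n)}.$$
\end{prop}

We fix $\epsilon$, take $n$ large, and write
$$r:=n^{1/(d+1)},\qquad V:=V_n,\qquad\ell:=\ell_n,\qquad\varphi:=\sqrt{\ell},\qquad\Omega:=[-n,n]^d\cap\Z^d.$$
Thus $a(n)=r^{d-1+o(1)}$. All the $o(1)$ terms below are uniform with respect to the path.

\begin{lemma}\label{l:obstacle}
With each path of length $n$, one can associate an integer $0\leq j\leq\ceil{\sqrt{\log n}}$, a set $S\subset\Omega$ and a function $u:\Z^d\to\R$ such that, with $s:=3^jr^{2\epsilon}$ and $q:=r^{-\epsilon}s$:
\begin{itemize}
\item[(a)] $u=s$ outside $\Omega$, and $|u-\varphi\vee s|\leq2q$ everywhere;
\item[(b)] $(\varphi-u)\Delta u\leq0$ at every site where $u>2s$;
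\item[(c)] $\En(u)\leq e^{\sqrt{\log n}}\,\En(u\vee3s)+1$;
\item[(d)] $u$ is determined by $j$, $S$ and the restriction of $\ell$ to $S$, and $|S|\leq Cq^{-2}\En(u)\log n$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j\geq0$, let $s_j:=3^jr^{2\epsilon}$ and $q_j:=r^{-\epsilon}s_j$. For $S\subset\Omega$, let $K_j(S)$ be the convex set of the functions which equal $s_j$ outside $\Omega$ and are within $q_j$ of $\varphi\vee s_j$ on $S$. Let $u_{j,S}$ be the unique minimizer of $\En$ on $K_j(S)$.

Start from $S=\emptyset$. As long as there is a site $x$ with $|u_{j,S}-\varphi\vee s_j|(x)>2q_j$, add the first such site to $S$, and call $S'$ the new set. Since $u_{j,S'}\in K_j(S)$, minimality gives
$$\En(u_{j,S'})\geq\En(u_{j,S})+\En(u_{j,S'}-u_{j,S}).$$
A function $f$ vanishing outside $\Omega$ satisfies $f(x)^2\leq G_\Omega(x,x)\En(f)$, where $G_\Omega$ is the Green function of the simple random walk killed outside $\Omega$. Moreover $G_\Omega(x,x)\leq C\log n$ for $d\geq2$ (see~\cite[Chapter 4]{LawLim}). The two minimizers differ by at least $q_j$ at $x$, so each addition increases the energy by at least $cq_j^2/\log n$. The procedure thus ends with a set $S_j$ and a function $u_j$ which satisfy (a) and (d).

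At a site where $u_j>2s_j$, we have $\varphi\vee s_j=\varphi$. The value of $u_j$ at this site can be moved slightly towards $\varphi$ without leaving $K_j(S_j)$, and the derivative of the energy with respect to this value is $-2\Delta u_j$. This gives (b).

It remains to choose $j$. Let $\mathfrak e_j$ be the minimum of $\En$ on $K_j(\Omega)$. Since $K_j(\Omega)\subset K_j(S_j)$ and $u_j\vee3s_j\in K_{j+1}(\Omega)$, we have
$$\En(u_j)\leq\mathfrak e_j,\qquad\mathfrak e_{j+1}\leq\En(u_j\vee3s_j).$$
Also $\mathfrak e_0\leq\En(\varphi)\leq\sum_x\varphi(x)^2=n$. Let $J:=\ceil{\sqrt{\log n}}$. Either $\mathfrak e_j\leq e^{\sqrt{\log n}}\mathfrak e_{j+1}$ for some $j<J$, or $\mathfrak e_J\leq1$. In both cases (c) holds for some $j\leq J$.
\end{proof}

We note for later use that $s=r^{2\epsilon+o(1)}$, that $s/2\leq u\leq2\sqrt n$ and $\ell\leq4u^2$ everywhere, and that $u\leq3s/2$ outside $V$.

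\subsection{Exponential martingales}

For a function $U:\Z^d\to(0,\infty)$ which is bounded away from $0$ and $\infty$, define
$$\A(U):=-\sum_{x\in V}\ell(x)\frac{\Delta U(x)}{U(x)}-b\sum_{x\in V}\frac{\partial U(x)}{U(x)}.$$
If $U$ is deterministic, the variable
$$\frac{U(X_n)}{U(X_0)}\prod_{k<n}\frac{U(X_k)}{\E_0(U(X_{k+1})|\F_k)}$$
has mean one. By~\eqref{e:step} and the inequality $1+z\leq e^z$, we get
\begin{equation}\label{e:mart}
\E_0\,e^{\A(U)}\leq\sup U/\inf U.
\end{equation}

We now build functions $U$ from the function $u$ of Lemma~\ref{l:obstacle}. Fix a smooth non-decreasing $\vartheta:\R\to[0,1]$, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$, and let $\Lambda(t):=\int_0^t\vartheta(t')\,dt'/t'$. Given a number $h\in[s,n]$ and a function $\chi:\Z^d\to[0,1]$, put $\gamma:=2\log(h/s)$ and, for $t>0$,
$$G(t):=2\Lambda(t/s)-2\Lambda(t/h)-\gamma,\qquad F_x(t):=\Lambda(t/h)+\chi(x)G(t).$$
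Finally, let
$$U_{h,\chi}(x):=\exp\big(F_x(u(x))\big).$$
Up to constant factors, $U_{h,\chi}$ behaves like $\ell^{\chi}$ where $s^2\ll\ell\ll h^2$, and like $\sqrt\ell$ where $\ell\gg h^2$. The first region will produce the second term of~\eqref{e:min}, and the second region the first term.

From $tF_x'(t)=\vartheta(t/h)+2\chi(x)(\vartheta(t/s)-\vartheta(t/h))$, we see that
\begin{equation}\label{e:F}
0\leq tF_x'(t)\leq2,\qquad t^2|F_x''(t)|\leq C,
\end{equation}
that $F_x=-\gamma\chi(x)$ on $(0,2s]$, and that $tF_x'(t)=1$ on $[3h,\infty)$. Similarly, $-\gamma\leq G\leq0$, $G$ is constant on $(0,2s]$ and vanishes on $[3h,\infty)$, and $0\leq tG'(t)\leq2$. As $\gamma\leq2\log n$, this implies
\begin{equation}\label{e:G}
|G(t)-G(t')|\leq C\log n\,\frac{|t-t'|}{t\vee t'}.
\end{equation}
We also have, for all $t,t'>0$,
\begin{equation}\label{e:taylor}
\Big|e^{F_x(t')-F_x(t)}-1-F_x'(t)(t'-t)\Big|\leq C\,\frac{(t'-t)^2}{t^2}.
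\end{equation}
Indeed, this is Taylor's formula when $|t'-t|\leq t/2$. Otherwise, it follows from $e^{F_x(t')-F_x(t)}\leq1\vee(t'/t)^2$.

\begin{lemma}\label{l:gain}
Let $\eta\in[0,1]$. Assume that $|\chi(x)-\chi(x')|\leq\eta/\log n$ whenever $x\sim x'$, and that $|\Delta\chi|\leq\eta^2/\log n$. Then
$$\A(U_{h,\chi})\geq\En(u\vee3h)+b\gamma\sum_{x\in V}\partial\chi(x)-C\mathcal R,$$
where
$$\mathcal R:=(r^{-\epsilon}+\eta)\,\En(u)+\eta h\sqrt{|V|\,\En(u)}+\eta^2h^2|V|.$$
\end{lemma}

\begin{proof}
Write $U=U_{h,\chi}$. For $x'\sim x$, let
$$Q_{xx'}:=e^{F_x(u(x'))-F_x(u(x))},\qquad\zeta_{xx'}:=(\chi(x')-\chi(x))\,G(u(x')),$$
and $\delta_{xx'}:=|u(x')-u(x)|/u(x)$. Then $U(x')/U(x)=Q_{xx'}e^{\zeta_{xx'}}$ and $|\zeta_{xx'}|\leq2\eta$. Hence $-\Delta U/U=\Gamma_1+\Gamma_2$, where
$$\Gamma_1(x):=\frac1{2d}\sum_{x'\sim x}(1-Q_{xx'}),\qquad\Gamma_2(x):=\frac1{2d}\sum_{x'\sim x}Q_{xx'}\big(1-e^{\zeta_{xx'}}\big).$$
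Note that $Q_{xx'}=1$ unless $x$ or $x'$ belongs to $V$, so that $\Gamma_1$ has finite support.

\smallskip\noindent\emph{Step 1: $\sum_x\ell|\Gamma_2|\leq C\mathcal R$.}
Suppose that $u(x)\geq6h$. Then $\zeta_{xx'}\neq0$ only if $u(x')<3h\leq u(x)/2$, and in this case $Q_{xx'}\leq1$. So
$$\ell(x)|\Gamma_2(x)|\leq C\eta\sum_{x'\sim x}(u(x')-u(x))^2.$$
Suppose that $u(x)<6h$. By~\eqref{e:G} and~\eqref{e:taylor},
$$Q_{xx'}\big(e^{\zeta_{xx'}}-1\big)=(\chi(x')-\chi(x))\,G(u(x))+O\big(\eta^2+\eta\delta_{xx'}+\eta\delta_{xx'}^2\big).$$
The average over $x'$ of the first term is $G(u(x))\Delta\chi(x)=O(\eta^2)$. So
$$\ell(x)|\Gamma_2(x)|\leq C\eta^2h^2+C\eta\sum_{x'\sim x}\Big(h|u(x')-u(x)|+(u(x')-u(x))^2\Big).$$
We sum over $x\in V$ and use the Cauchy--Schwarz inequality.

\smallskip\noindent\emph{Step 2: $\sum_x(\ell-u^2)\Gamma_1\geq-Cr^{-\epsilon}\En(u)$.}
By~\eqref{e:taylor},
$$\Gamma_1(x)=-F_x'(u(x))\,\Delta u(x)+O\Big(\sum_{x'\sim x}\delta_{xx'}^2\Big).$$
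If $u(x)>2s$, then $|\ell-u^2|\leq5qu$ at $x$, and the product of $\ell-u^2$ with the first term is non-negative by Lemma~\ref{l:obstacle}~(b). If $u(x)\leq2s$, then the first term vanishes, $\Gamma_1(x)\leq0$ because $F_x$ is minimal at $u(x)$, and $\ell-u^2\leq5qu$ at $x$. In both cases,
$$(\ell-u^2)(x)\,\Gamma_1(x)\geq-Cq\,u(x)\sum_{x'\sim x}\delta_{xx'}^2\geq-C\frac qs\sum_{x'\sim x}(u(x')-u(x))^2,$$
and $q/s=r^{-\epsilon}$.

\smallskip\noindent\emph{Step 3: $\sum_xu^2\Gamma_1\geq\En(u\vee3h)-C\mathcal R$.}
Consider an edge $\{x,x'\}$ with $t:=u(x)\geq t':=u(x')$. Its contribution to the sum is $1/(2d)$ times
$$t^2(1-1/z)+t'^2(1-z'),\qquad z:=e^{F_x(t)-F_x(t')},\quad z':=e^{F_{x'}(t)-F_{x'}(t')}.$$
By~\eqref{e:F}, $z$ and $z'$ belong to $[1,(t/t')^2]$. They are equal unless $t'<3h$ and $t>2s$. In that case $x\in V$ and, by~\eqref{e:G},
$$t'^2|z-z'|\leq t^2|\log z-\log z'|\leq C\eta\,t(t-t')\leq C\eta\big(h(t-t')+(t-t')^2\big).$$
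So replacing $z'$ by $z$ on all edges changes the sum by at most $C\mathcal R$. It is then enough to check that
$$H(z):=t^2(1-1/z)+t'^2(1-z)\geq\big(t\vee3h-t'\vee3h\big)^2.$$
We have $H(z)=(z-1)(t^2/z-t'^2)\geq0$, which settles the case $t\leq3h$. If $t'\geq3h$, then $z=t/t'$ and $H(z)=(t-t')^2$. If $t'<3h<t$, then $t/(3h)\leq z\leq3ht/t'^2$. The function $H$ is concave, and at both ends of this interval it equals $(t-3h)(t-t'^2/(3h))\geq(t-3h)^2$.

\smallskip\noindent\emph{Step 4: $-\sum_{x\in V}\partial U/U\geq\gamma\sum_{x\in V}\partial\chi-C\mathcal R$.}
Let $f:=\log U$, and fix $x\in V$. With $z:=f(x+e_1)-f(x)$, we have
$$\frac{\partial U(x)}{U(x)}-\partial f(x)\leq\frac12(e^z-1-z).$$
Put $\delta':=2|u(x+e_1)-u(x)|/s$. By~\eqref{e:F}, $|z|\leq2\log(1+\delta')+2\eta$, whence $e^z-1-z\leq C(\delta'^2+\eta^2)$. Replacing $\partial U/U$ by $\partial f$ therefore costs at most $C(s^{-2}\En(u)+\eta^2|V|)\leq C\mathcal R$.

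Now write $f=f_0-\gamma\chi$, where $f_0(x):=F_x(u(x))-F_x(2s)$. The function $f_0$ is non-negative and vanishes where $u\leq2s$. It has finite support, so the sum of $\partial f_0$ over $\Z^d$ is zero, and
$$-\sum_{x\in V}\partial f(x)=\gamma\sum_{x\in V}\partial\chi(x)+\sum_{x\notin V}\partial f_0(x).$$
If $x\notin V$, $x'\sim x$ and $f_0(x')\neq0$, then $u(x)\leq3s/2$ and $u(x')>2s$, so that
$$f_0(x')\leq2\log\frac{u(x')}{2s}\leq\frac{u(x')-u(x)}{s}\leq\frac{2(u(x')-u(x))^2}{s^2}.$$
The sum over $x\notin V$ is thus at least $-Cs^{-2}\En(u)$. The four steps together prove the lemma.
\end{proof}

\subsection{Estimate on the range}

\begin{proof}[Proof of Proposition~\ref{p:range}]
We use two test functions. The first one is $U_1:=U_{s,0}$. To define the second one, let
$$h:=r^{1/2-2\epsilon},\qquad\rho:=\ceil{r^{1-\epsilon}},\qquad w:=(u-3h)_+.$$
For large $n$, we have $h\geq s$, and $w$ vanishes outside $V$. Partition $\Z^d$ into the boxes $k+\{0,\ldots,\rho-1\}^d$, $k\in\rho\Z^d$. Call a box full if $w$ vanishes at no more than $r^{-\epsilon}\rho^d$ of its sites. Let $A\subset\Z^{d-1}$ be the union of the projections of the full boxes along $e_1$. In each column of boxes which contains a full box, select the leftmost full box, and let $\mathcal K$ be the set of the corners $k=(k_1,k')$ of the selected boxes. Thus $|A|=|\mathcal K|\rho^{d-1}$. Fix a smooth $\psi:\R^{d-1}\to[0,1]$, with compact support in $(0,1)^{d-1}$ and $\int\psi>1-\epsilon$, and define
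$$\chi(x):=\sum_{k\in\mathcal K}\psi\Big(\frac{y-k'}\rho\Big)\,\vartheta\Big(2+\frac{x_1-k_1}\rho\Big),\qquad U_2:=U_{h,\chi}.$$
The terms of this sum have disjoint supports. So $\chi$ takes values in $[0,1]$, and it satisfies the assumptions of Lemma~\ref{l:gain} with $\eta=C\rho^{-1}\log n$.

\smallskip\noindent\emph{Step 1: the union bound.}
Both $U_1$ and $U_2$ are determined by the data $(j,S,\ell|_S)$, and they satisfy $\sup U_i/\inf U_i\leq n^C$. There are at most $n^{C(m+1)}$ possible data with $|S|=m$. We apply~\eqref{e:mart} and Markov's inequality to the two deterministic functions associated with each of them. If $C_0$ is large enough, we find that, outside an event of probability at most $e^{-\beta a(n)}$,
\begin{equation}\label{e:good}
\A(U_i)\leq\beta a(n)+C_0(|S|+1)\log n,\qquad i=1,2.
\end{equation}
It remains to show that, for large $n$, no path satisfies both~\eqref{e:good} and $|V|\leq r^{d+\epsilon}$. Consider such a path.

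\smallskip\noindent\emph{Step 2: a bound on the energy.}
Lemma~\ref{l:gain}, with $\eta=0$, and Lemma~\ref{l:obstacle}~(c) give
$$\A(U_1)\geq e^{-\sqrt{\log n}}\big(\En(u)-1\big)-Cr^{-\epsilon}\En(u).$$
By Lemma~\ref{l:obstacle}~(d), $|S|\log n\leq r^{-2\epsilon+o(1)}\En(u)$. Comparing with~\eqref{e:good}, we obtain
\begin{equation}\label{e:apriori}
\En(w)\leq\En(u)\leq r^{d-1+o(1)},\qquad(|S|+1)\log n=o(a(n)).
\end{equation}

\smallskip\noindent\emph{Step 3: the cost of the lines.}
We apply Lemma~\ref{l:gain} to $U_2$. Here $\eta^2h^2|V|\leq r^{d-1-\epsilon+o(1)}$, so~\eqref{e:apriori} yields $\mathcal R\leq r^{d-1-\epsilon/2+o(1)}=o(a(n))$. Also $\gamma=(1-8\epsilon+o(1))\log r$ and $\En(u\vee 3h)=\En(w)$.

Next, $0\leq\partial\chi\leq C/\rho$ everywhere, and the sum of $\partial\chi$ over a selected box is $(\int\psi+o(1))\rho^{d-1}$. At most $r^{-\epsilon}\rho^d$ sites of such a box lie outside $V$. Hence $\sum_{x\in V}\partial\chi(x)\geq(1-\epsilon)|A|$ for large $n$, and~\eqref{e:good} implies
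\begin{equation}\label{e:two}
\En(w)+(1-9\epsilon)\,b\,|A|\log r\leq(\beta+o(1))\,a(n).
\end{equation}
In particular, $|A|\leq r^{d-1+o(1)}$.

\smallskip\noindent\emph{Step 4: the cost of the lateral confinement.}
We have $|w-\varphi|\leq4h\un_V$ and $h^2|V|\leq nr^{-3\epsilon}$. Since $\sum\varphi^2=n$, it follows that $\sum w^2\sim n$.

Let $B$ be a box, $\bar w$ the average of $w$ on $B$, and $\En_B(w)$ the part of $\En(w)$ coming from the edges of $B$. The Poincar\'e inequality states that $\sum_B(w-\bar w)^2\leq C\rho^2\En_B(w)$. If $B$ is not full, the left-hand side is at least $r^{-\epsilon}\rho^d\bar w^2$, so that $\sum_Bw^2\leq Cr^{\epsilon}\rho^2\En_B(w)$. Put $W(y):=(\sum_{x_1}w(x_1,y)^2)^{1/2}$. By~\eqref{e:apriori} and the triangle inequality in $\ell^2(\Z)$,
$$\sum_{y\notin A}W(y)^2\leq r^{d+1-\epsilon+o(1)},\qquad\sum_{\{y,y'\}:\,y\sim y'}(W(y)-W(y'))^2\leq2d\,\En(w).$$

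Let $\widetilde W$ be the multilinear interpolation of $W$ on $\R^{d-1}$. On a unit cell, each partial derivative of $\widetilde W$ is a convex combination of the increments of $W$ along the parallel edges. Hence $\int|\nabla\widetilde W|^2\leq2d\,\En(w)$. Moreover, the squared $L^2$ distance between $\widetilde W$ and $y\mapsto W(\floor y)$ is at most $C\En(w)$. With $\widetilde A:=A+[0,1)^{d-1}$, we deduce that
$$\int\widetilde W^2\sim n,\qquad\int_{\widetilde A^c}\widetilde W^2\leq r^{d+1-\epsilon+o(1)}.$$
Let $\xi:=r^{1-\epsilon/4}$, and define $t>0$ by the condition that $\{\widetilde W>\xi\}$ has volume $\omega t^{d-1}$. Then
$$\omega t^{d-1}\leq|A|+r^{d-1-\epsilon/2+o(1)},\qquad\int(\widetilde W\wedge\xi)^2\leq\xi^2|A|+\int_{\widetilde A^c}\widetilde W^2=o(n).$$
The Faber--Krahn inequality states that $\int|\nabla f|^2\geq\lambda t^{-2}\int f^2$ for every compactly supported Lipschitz function $f$ on $\R^{d-1}$ such that $\{f\neq0\}$ has volume $\omega t^{d-1}$. Applied to $f=(\widetilde W-\xi)_+$, it gives
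$$\En(w)\geq(1-o(1))\frac{\lambda n}{2dt^2}.$$
Inserting the last estimates in~\eqref{e:two}, we arrive at
$$(1-9\epsilon)\left(\frac{\lambda n}{2dt^2}+b\,\omega\,t^{d-1}\log r\right)\leq(\beta+o(1))\,a(n).$$
Since $\beta<(1-9\epsilon)c_*$, this contradicts~\eqref{e:min} for large $n$.
\end{proof}

\subsection{Estimates on the displacement of the walk}

\begin{lemma}\label{l:displacement}
For every $\beta<c_*$, there is an $\epsilon>0$ such that, for all large $n$,
$$\P_0\Big(Z_n\leq\frac b2\,n^{\frac{d+\epsilon}{d+1}}\Big)\leq e^{-\beta a(n)}.$$
\end{lemma}

\begin{proof}
Choose $\epsilon\in(0,1/10)$ with $\beta<(1-9\epsilon)c_*$, and let $R:=n^{(d+\epsilon)/(d+1)}$. If $Z_n\leq bR/2$, then $|V_n|\leq R$ or $N_n\geq bR/2$. The first event is handled by Proposition~\ref{p:range}, with a slightly larger $\beta$. By~\eqref{e:azuma}, the second one has probability at most $\exp(-b^2R^2/(8n))$, and $R^2/n\gg a(n)$.
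\end{proof}

On $\{D<\infty\}$, let $M:=\max_{0\leq k\leq D}Z_k$.

\begin{lemma}\label{l:excursion}
For all integers $m\geq1$,
\begin{align*}
\P_0(D<\infty,\ M\geq m)&\leq C\exp\big(-c\,m^{(d-1)/d}\big),\\
\P_0(D<\infty,\ M-vD\geq m)&\leq Ce^{-cm}.
\end{align*}
\end{lemma}

\begin{proof}
Applying~\eqref{e:azuma} at the first visit to level $m$, we get
\begin{equation}\label{e:back}
\P_0(D\leq t,\ M\geq m)\leq e^{-m^2/(2t)}.
\end{equation}
By Lemma~\ref{l:displacement},
$$\P_0(t<D<\infty)\leq\sum_{k>t}\P_0(Z_k\leq0)\leq Ce^{-t^\alpha}.$$
The choice $t=m^{(d+1)/d}$ gives the first estimate. If $M-vD\geq m$, then $M=i$ and $D\leq i/v$ for some $i\geq m$. By~\eqref{e:back}, this has probability at most $\sum_{i\geq m}e^{-vi/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:tail}}

We use the decomposition of $\kappa$ into attempts from~\cite{SznZer,BerRam}. Let $S_0$ be the time of the first visit to level $1$. Given $S_k$, let $D_k$ be the first time $i>S_k$ with $Z_i\leq Z_{S_k}$. If $D_k<\infty$, let $M_k:=\max_{S_k\leq i\leq D_k}Z_i-Z_{S_k}$, and let $S_{k+1}$ be the time of the first visit to level $Z_{S_k}+M_k+1$. With $K:=\inf\{k;\ D_k=\infty\}$, we have $\kappa=S_K$, so that
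$$Z_\kappa=1+\sum_{k<K}(M_k+1),\qquad\kappa\geq\sum_{k<K}(D_k-S_k).$$
By Remark~\ref{r:record}, for every function $g\geq0$,
\begin{equation}\label{e:geometric}
\E_0\prod_{k<K}g(M_k,D_k-S_k)=\P_0(D=\infty)\sum_{i\geq0}\Big(\E_0\big(g(M,D);\,D<\infty\big)\Big)^i.
\end{equation}
Consider the two choices
$$g(M,D)=\exp\big(\theta(M+1)^{(d-1)/d}\big),\qquad g(M,D)=\exp\big(\theta(M+1-vD)\big).$$
In both cases, Lemma~\ref{l:excursion} and dominated convergence show that $\E_0(g(M,D);\,D<\infty)$ tends to $\P_0(D<\infty)<1$ as $\theta\downarrow0$. So~\eqref{e:geometric} is finite for small $\theta>0$. The second choice gives $\E_0\exp(\theta(Z_\kappa-v\kappa))<\infty$. Since $t\mapsto t^{(d-1)/d}$ is subadditive, the first one gives
$$\E_0\exp\big(\theta Z_\kappa^{(d-1)/d}\big)<\infty.$$

Now let $\beta<c_*$, take $\epsilon$ from Lemma~\ref{l:displacement}, and put $m:=\frac b2n^{(d+\epsilon)/(d+1)}$. On $\{\kappa\geq n\}$, we have $Z_n\leq Z_\kappa$. Therefore, for large $n$,
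$$\P_0(\kappa\geq n)\leq\P_0(Z_n\leq m)+\P_0(Z_\kappa>m)\leq e^{-\beta a(n)}+C\exp\big(-\theta m^{(d-1)/d}\big).$$
As $m^{(d-1)/d}\gg a(n)$ and $\beta<c_*$ is arbitrary, $\P_0(\kappa\geq n)\leq\exp(-(c_*+o(1))a(n))$. The same bound holds under $\hP$, since $\hP\leq C\P_0$. The matching lower bounds, under both measures, are given by Lemma~\ref{l:slow}~(ii). \qed

\end{document}
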